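\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}

\title{Tangle decompositions, boundary orders, and left-orderable Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a knot in $S^3$ is the union of two hyperbolic tangles, with any number of strings, then every nontrivial Dehn surgery on it has left-orderable fundamental group. More generally, it is enough that both tangle exteriors have incompressible boundary and a Thurston norm which is not identically zero. For two strings, this verifies the $L$-space conjecture of Boyer-Gordon-Watson for all surgeries on these knots. The main tool is an extension theorem for left orders on an incompressible boundary surface of arbitrary genus. We prove it with a sutured hierarchy in which the boundary is treated as an ideal vertex.
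\end{abstract}

\tableofcontents

\section{Introduction}

Let $K\subset S^3$ be a knot with exterior $M$, and let $M(r)$ denote the Dehn filling of slope $r$. An \emph{$n$-string tangle decomposition} of $K$ is a 2-sphere $C$ which meets $K$ transversely in $2n$ points. The planar surface $C'=C\cap M$ cuts $M$ into two \emph{tangle exteriors} $T_1$ and $T_2$, each bounded by a closed surface of genus $n$. The decomposition is \emph{essential} if $C'$ is incompressible and not boundary-parallel. For $n=2$, $C$ is then an \emph{essential Conway sphere}. A \emph{left order} on a group is a total order preserved by left multiplication, and a nontrivial group with a left order is \emph{left-orderable}.

Boyer, Gordon and Watson \cite{bgw} conjectured that an irreducible rational homology sphere has left-orderable fundamental group exactly when it is not an $L$-space. Baker and Moore \cite{bm} conjectured that a knot with an essential tangle decomposition has no nontrivial $L$-space surgery. The latter is a theorem of Krcatovich \cite{krc} for $n=1$ and of Lidman-Moore-Zibrowius \cite{lmz} for $n=2$. Together they lead to the following conjecture, put forward by Wang \cite{wang}.

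\begin{conjecture}\label{conj}
If $K$ has an essential tangle decomposition, then $\pi_1(M(r))$ is left-orderable for every $r\in\Q$ such that $M(r)$ is irreducible.
\end{conjecture}

The irreducibility assumption is not in \cite{wang}, but it is needed. The $(2,k)$-cable of a composite knot has an essential Conway sphere, and its $2k$-surgery has an $\mathbb{RP}^3$ summand.

Boyer, Gordon and Hu \cite{bgh2} proved the case $n=1$. For $n=2$, Wang used real ideal points of character varieties to treat all sufficiently large slopes on three two-parameter families of knots. In this paper we prove Conjecture \ref{conj} for every $n$ and every slope when the two tangles are hyperbolic, and in fact under a weaker hypothesis.

Our first result supplies the orders on each tangle. Given a homomorphism $\tau:G\to\Z$, call a left order on $G$ \emph{$\tau$-positive} if $g>1$ whenever $\tau(g)>0$. Let $N$ be a 3-manifold with connected incompressible boundary $S$. We say that $\tau\in H^1(S;\Z)$ is \emph{detected} in $N$ if every $\tau$-positive order on $\pi_1(S)$ extends to a left order on $\pi_1(N)$ such that
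\begin{equation}\label{eq:detect}
g\gamma g^{-1}>1\quad\text{for all } g\in\pi_1(N) \text{ and all } \gamma\in\pi_1(S) \text{ with } \tau(\gamma)>0.
\end{equation}
Reversing all orders shows that $-\tau$ is then detected too. We write $x$ for the Thurston norm on $H_2(N,S)$.

\begin{mainthm}\label{thmA}
Let $N$ be a compact, connected, oriented, irreducible 3-manifold with $H^2(N;\Z)=0$ and nonempty incompressible boundary $S$. For every nonzero $\alpha\in H_2(N,S;\Z)$ there is a class $\tau\in H^1(S;\Z)$ such that:
\begin{enumerate}
\item $\tau(\partial\alpha)=x(\alpha)$, and $\tau(\partial\beta)=0$ whenever $x(\beta)=0$;
\item $\tau+\psi|_S$ is detected in $N$ for every $\psi\in H^1(N;\Z)$.
\end{enumerate}
\end{mainthm}

When $S$ is a torus, detection is a form of the order-detection of slopes studied by Boyer and Clay \cite{bc}. In that case Theorem \ref{thmA} corresponds to the theorem of Boyer-Gordon-Hu \cite[Theorem 1.3]{bgh1} that slopes of distance one from the longitude are detected.

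Our second result is the main theorem.

\begin{mainthm}\label{thmB}
Let $M=T_1\cup_{C'}T_2$ be an $n$-string tangle decomposition of a knot exterior, where $n\ge1$. Suppose that each $T_i$ has incompressible boundary, and that the Thurston norm on $H_2(T_i,\partial T_i)$ is not identically zero. Then $\pi_1(M(r))$ is left-orderable for every $r\in\Q$.
\end{mainthm}

The hypotheses concern each tangle separately, so the conclusion survives any regluing which yields a knot. Call a tangle \emph{hyperbolic} if its exterior has a hyperbolic metric with totally geodesic boundary.

\begin{mainthm}\label{thmC}
Let $K$ be any knot obtained by gluing two hyperbolic $n$-string tangles. Then $M(r)$ is irreducible and has left-orderable fundamental group for every $r\in\Q$. If $n=2$, the conjecture of Boyer-Gordon-Watson holds for every surgery on $K$.
\end{mainthm}

As in \cite{wang}, we break the longitude into pieces lying in the two tangles, and we need their translation numbers to cancel. In \cite{wang} this is a coincidence which is checked family by family. Here each tangle contributes a Thurston norm, with a sign that we may choose. The two norms are usually different. However, $\tau$-positivity does not change when $\tau$ is multiplied by a positive number, so we can weight each tangle by the norm of the other. This is possible because $C'$ is planar, which lets us normalize both classes to vanish on $C'$.

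Several ingredients have earlier sources. Playing two oppositely oriented sides against each other goes back to work on composite knots \cite{dr,bgh2}. Our hierarchies adapt those of Gabai \cite{gabai} and Scharlemann \cite{sch}, with ideally triangulated surfaces as in Lackenby \cite{lack}. Our gluing lemma is modeled on the amalgamation arguments of Bludov-Glass \cite{bg} and on the leftmost rule for universal circles \cite{cald}.

Other work on orderable fillings uses representations into $\widetilde{PSL}_2(\mathbb R)$ \cite{cd,gao} or pseudo-Anosov monodromies \cite{zung,zhao}. Wu \cite{wu1} constructed essential laminations which survive surgery on knots with essential Conway spheres. Taut foliations in all surgeries are known for many composite and arborescent knots \cite{dr,santoro}.

We do not prove Conjecture \ref{conj} in full. In particular, Theorem \ref{thmB} does not apply when a tangle exterior is a handlebody. This is the case for the families in \cite{wang}, so our results do not contain those.

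\subsection{Outline of the paper}

Section \ref{sec:glue} proves a gluing lemma for ordered sets. Section \ref{sec:hier} constructs the hierarchies. Section \ref{sec:detect} combines the two and proves Theorem \ref{thmA}. Section \ref{sec:fill} proves Theorem \ref{thmB}. Section \ref{sec:examples} proves Theorem \ref{thmC} and gives examples, and Section \ref{sec:future} describes what remains open.

\section{Ordered sets and gluing}\label{sec:glue}

\subsection{Conventions and known results}

We write $X+Y$ and $\sum_iX_i$ for concatenations of ordered sets. An \emph{ordered $G$-set} is a linearly ordered set on which $G$ acts by order-preserving bijections. \emph{Cyclically ordered $G$-sets} are defined in the same way. Embeddings are always equivariant and order-preserving. To avoid basepoints we often use local systems. On a connected space, a local system of ordered sets is the same thing as an ordered set with an action of the fundamental group.

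A \emph{cut} of a cyclically ordered set $X$ is a linear order which induces the cyclic order. If $\emptyset\ne X\subset Y$, then each $y\in Y\setminus X$ \emph{lies in} the cut obtained by reading $X$ starting from $y$. The points of $Y$ in a given cut form a linearly ordered interval.

Suppose that $G$ has a left order $>_0$ and that $y$ is a point of an ordered $G$-set. Declare $g>1$ if $gy>y$, or if $gy=y$ and $g>_01$. This is a left order, the \emph{order at $y$}. Now let $\Sigma\to G$ be a homomorphism and $o$ a left order on $\Sigma$. If the ordered $\Sigma$-set $(\Sigma,o)$ embeds in an ordered $G$-set, then $\Sigma\to G$ is injective, and the order at the image of $1$ extends $o$.

\begin{theorem}[{\cite[Theorem 1.1]{brw}}]\label{brw}
A compact, connected, orientable, irreducible 3-manifold with positive first Betti number has left-orderable fundamental group.
\end{theorem}

\begin{theorem}[Bludov-Glass {\cite[Theorem A]{bg}}, Chiswell \cite{chis}]\label{bgc}
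Consider a finite tree of groups. Suppose that each vertex group is given a nonempty conjugation-invariant set of left orders. Suppose also that, for each edge, the two adjacent sets restrict to the same set of orders on the edge group. Then the fundamental group of the tree of groups has a left order.
\end{theorem}

\subsection{The gluing lemma}

\begin{lemma}\label{cyclic}
Let $E$ be a cyclic subgroup of a group $G$ which has a left order. Then every ordered $E$-set embeds in an ordered $G$-set.
\end{lemma}

\begin{proof}
The convex hulls of the $E$-orbits partition the set into invariant intervals. It suffices to treat one interval and concatenate the results. If the interval is a point, let $G$ fix it. Otherwise a generator $h$ of $E$ moves all of its points up, and it equals $\sum_{k\in\Z}h^kD$, where $D=[y,hy)$ for one of its points $y$. Choose a left order on $G$ with $h>1$, order $G\times D$ lexicographically, and send $h^kd$ to $(h^k,d)$.
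\end{proof}

\begin{lemma}\label{glue}
Let $Z$ be a compact 3-manifold such that the fundamental group of each component has a left order. Let $\widehat Z$ be obtained by identifying two disjoint $\pi_1$-injective copies $F_+,F_-\subset\partial Z$ of a compact surface $F$. Let $\cX$ and $\cC$ be local systems of nonempty cyclically ordered sets on $Z$ and $F$, with embeddings $\cC\to\cX|_{F_\pm}$. Suppose that, on each component of $F$, every cut of the fiber of $\cC$ has cyclic stabilizer.

Then there is a local system of cyclically ordered sets on $\widehat Z$ whose pullback to $Z$ contains $\cX$, and in which the two embeddings of $\cC$ agree.
\end{lemma}

\begin{proof}
Put $\cX_0=\cX$ and $\cC_0=\cC$, and suppose that embeddings $\cC_k\to\cX_k|_{F_\pm}$ are given. Let $\cC_{k+1}$ be the union of $\cX_k|_{F_+}$ and $\cX_k|_{F_-}$ along $\cC_k$. Order it by placing, in each cut of $\cC_k$, the points from $F_+$ before those from $F_-$. We will construct $\cX_{k+1}\supset\cX_k$ so that both inclusions $\cX_k|_{F_\pm}\to\cX_{k+1}|_{F_\pm}$ extend to embeddings of $\cC_{k+1}$. In the union over all $k$, the two embeddings are onto, and they define the required gluing.

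Fix a component of $Z$, with group $G$, and let $X$ be the fiber of $\cX_k$. Each component of $F_+\cup F_-$ in its boundary gives a subgroup $E\le G$ and a cyclically ordered $E$-set $Y\supset X$, the fiber of $\cC_{k+1}$. Choose one cut $\kappa$ of $X$ from each $E$-orbit of cuts, and let $L$ be the set of points of $Y$ lying in $\kappa$. Since $\kappa$ restricts to a cut of $\cC$, its stabilizer $E_\kappa$ is cyclic. By Lemma \ref{cyclic}, the ordered $E_\kappa$-set $L$ embeds in an ordered $G_\kappa$-set $\widehat L$.

Adjoin $G\times_{G_\kappa}\widehat L$ to $X$, placing the block $g\widehat L$ in the cut $g\kappa$. Do this for all pairs $(E,\kappa)$ at once. If several blocks fall in one cut, arrange them according to a fixed linear order on the set of pairs. The result is a cyclically ordered $G$-set, and $el\mapsto[e,l]$ extends the inclusion of $X$ to an embedding of $Y$.
\end{proof}

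\begin{remark}\label{linear}
If $F$ consists of annuli, the hypothesis on stabilizers is automatic. The lemma then also holds for linearly ordered sets, which may be empty. Indeed, adjoin a fixed point $\infty$ to every fiber of $\cX$ and of $\cC$, apply the lemma, and remove $\infty$.
\end{remark}

\section{Ideal sutured hierarchies}\label{sec:hier}

We now construct hierarchies relative to a subsurface $P$ of the boundary. After doubling along $P$, they become sequences of taut sutured decompositions which are invariant under the reflection. The results of \cite{gabai,sch} do not provide invariant surfaces, so we give proofs.

\subsection{Ideal surfaces}

A \emph{piece} is a compact, connected, oriented, irreducible 3-manifold $N$ with $\partial N\ne\emptyset$ and $H^2(N;\Z)=0$. Then $H_2(N)=0$ and $\partial N$ is connected. Either $N$ is a ball or Theorem \ref{brw} applies, so $\pi_1(N)$ has a left order. Tangle exteriors are pieces.

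Fix a compact $\pi_1$-injective subsurface $P\subset\partial N$ with no sphere component, and let $R$ be the closure of $\partial N\setminus P$. The double $DN$ of $N$ along $P$ is irreducible. An \emph{ideal arc} is an embedded arc in $R$ which meets $P$ exactly in its endpoints. It is \emph{essential} if it is not homotopic in $N$, rel endpoints, into $P$. Equivalently, its double is nontrivial in $\pi_1(DN)$.

An \emph{ideal surface} is a compact oriented surface $F$, properly embedded in $N$ or contained in $R$, with the following properties. Every component meets $P$. The part of $\partial F$ outside $P$ is a union of ideal arcs, called \emph{sides}. No component is a disk with fewer than two sides. Put
\[
c(F)=-\chi(DF)=-2\chi(F)+\#\{\text{sides of }F\}.
\]
This number is additive under gluing along sides, and it is nonnegative on each component. A component with $c=0$ is a bigon or an annulus without sides. A component with $c>0$ can be cut along arcs into $c$ ideal triangles.

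Let $A\subset R$ be a union of disjoint bands around essential ideal arcs. For $\zeta\in H_2(N,P\cup A)$, let $\|\zeta\|$ be the Thurston norm of the doubled class $D\zeta\in H_2(DN,DA)$. This is a seminorm \cite{thnorm}, \cite[Section 1]{sch}.

\begin{lemma}\label{half}
$\|\zeta\|$ is the least value of $c(F)$ over ideal surfaces which represent $\zeta$ and whose sides are parallel to the cores of the bands. The minimum is attained by a surface whose sides in each band are coherently oriented. In particular, adding bands does not change $\|\zeta\|$.
\end{lemma}

\begin{proof}
Doubling shows that $\|\zeta\|\le c(F)$. Conversely, let $Q$ be a norm-minimizing representative of $D\zeta$. Cap off trivial boundary curves, tube together adjacent boundary curves of opposite orientation, and discard spheres. Now $\partial Q$ consists of doubled cores, coherently oriented in each annulus. These curves are nontrivial in $\pi_1(DN)$, so $Q$ has no disk components.

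Make $Q$ transverse to $P$, and remove by isotopy all circles of $Q\cap P$ which bound disks in $Q$. After reflecting one of them, both halves $Q_1,Q_2$ of $Q$ represent $\zeta$. Neither contains a disk with fewer than two sides, because the sides are essential. Since $c(Q_1)+c(Q_2)=-2\chi(Q)=2\|\zeta\|$, one half has $c\le\|\zeta\|$. Its closed components are null-homologous and may be discarded.
\end{proof}

\subsection{Taut patterns and tight surfaces}

\begin{definition}
A \emph{pattern} on a piece $N$ consists of $P$ as above and a decomposition $R=R_+\cup R_-$ into ideal surfaces which meet along their sides. These sides are the \emph{sutures}, and the components of $R_\pm$ are the \emph{faces}. We orient $R_+$ by the outward normal and $R_-$ by the inward normal, and we put $\rho=[R_+]=[R_-]$. The pattern is \emph{taut} if each doubled face is $\pi_1$-injective in $DN$ and $c(R_+)=c(R_-)=\|\rho\|$.
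\end{definition}

In a taut pattern the faces are $\pi_1$-injective, and an arc which is essential in a face is essential in $N$. In particular the sutures are essential, so $\|\rho\|$ is defined.

Let $F$ be a properly embedded ideal surface whose sides are essential and miss the sutures. Cut $N$, $P$ and $R_\pm$ along $F$, and write $N'$ and $P'$ for the first two results. Let $F_+$ and $F_-$ be the copies of $F$ whose normals point out of and into $N'$. Define $R'_\pm$ to be the union of $F_\pm$ with the cut surface $R_\pm$. Each side of $F$ gives one new suture and one \emph{seam}, along which $F_\pm$ is joined to $R_\pm$. Thus $c(R'_\pm)=c(R_\pm)+c(F)$.

We call a nonempty such $F$ \emph{tight} if
\begin{equation}\label{eq:tight}
\|\rho+[F]\|=\|\rho\|+c(F)
\end{equation}
and no nonempty union of its components vanishes in $H_2(N,\partial N)$. By the triangle inequality, \eqref{eq:tight} passes to unions of components. Hence each component of a tight surface is tight and nonseparating.

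\begin{lemma}\label{exist}
In a taut pattern, every nonzero class in $H_2(N,\partial N)$ is represented by a tight surface.
\end{lemma}

\begin{proof}
Choose essential ideal arcs, including the sutures, which cut the faces into triangles and bigons. Let $A$ be the union of their bands. Then $H_1(\partial N,P\cup A)=0$, so the given class lifts to some $\zeta\in H_2(N,P\cup A)$.

The integers $\|\zeta+k\rho\|-k\|\rho\|$, for $k\ge0$, are at least $-\|\zeta\|$. Choose $k$ which minimizes them. By Lemma \ref{half}, there is an ideal surface $F$ in the class $\zeta+k\rho$ with $c(F)=\|\zeta+k\rho\|$, and we may push its sides off the sutures. The choice of $k$ gives $\|\rho+[F]\|\ge\|\rho\|+c(F)$, so \eqref{eq:tight} holds. Since $\rho$ vanishes in $H_2(N,\partial N)$, the surface $F$ represents the given class. Finally, discard a maximal null-homologous union of components.
\end{proof}

\begin{lemma}\label{decomp}
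If the pattern on $N$ is taut and $F$ is tight, then $F$ is $\pi_1$-injective, and each component of $N'$ is a piece with a taut pattern.
\end{lemma}

\begin{proof}
We use the following observation twice. Suppose that a norm-minimizing surface has no sphere components and that its boundary curves are nontrivial in the ambient manifold. Then it can be compressed only on a torus component, since any other compression would lower its norm.

By \eqref{eq:tight}, $\|[F]\|=c(F)$, so $DF$ is norm-minimizing. A compressible torus in $DN$ is null-homologous, so it cannot be a component of $DF$. Hence $DF$ and its retract $F$ are $\pi_1$-injective. The closed curves of $F\cap P$ are therefore essential, and $P'$ is $\pi_1$-injective. Every component of $F$ meets $\partial N$. It follows that $N'$ is irreducible, and that $H^3(N,N')\cong H^2(F)=0$, so $H^2(N')=0$.

The sutures of $N'$ are essential in $N$, hence in $N'$. Let $Q\subset N'$ be an ideal surface representing $[R'_+]$. Regarded as a surface in $N$, it represents $\rho+[F]$. Therefore
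\[
c(Q)\ge\|\rho\|+c(F)=c(R'_\pm).
\]
By Lemma \ref{half}, $DR'_+$ and $DR'_-$ are norm-minimizing in every component of $DN'$.

If a doubled face were a compressible torus, it would be the whole boundary of a solid torus component of $DN'$. This is impossible, because each component of $N'$ meets both $F_+$ and $F_-$. Otherwise the adjacent components of $F$ would form a null-homologous union.
\end{proof}

\subsection{Termination}

\begin{prop}\label{hierarchy}
Every piece with a taut pattern can be reduced to a ball by finitely many decompositions along connected tight surfaces.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a handlebody.} Let $h(N)$ be the largest number of disjoint, pairwise nonparallel, closed incompressible surfaces of positive genus in $N$. It is finite by Haken's finiteness theorem \cite[Chapter III]{jaco}.

Suppose that $N$ is not a handlebody. Then $N$ is obtained by attaching 1-handles to a manifold $N_0$ with incompressible boundary, and some component $S_0$ of $\partial N_0$ has positive genus. Since $H_2(N)=0$, the surface $S_0$ is the whole boundary of a component of $N_0$. Hence $H_1(S_0;\Q)\to H_1(N;\Q)$ is nonzero. By Lemma \ref{exist}, some connected tight $F$ has nonzero intersection number with a curve in $S_0$.

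Take a maximal family of surfaces in $N'$. They are incompressible in $N$. No two are parallel in $N$, since $F$ is connected and meets $\partial N$, and so would miss the product region. The family can be isotoped into the interior of $N_0$. No member is parallel to $S_0$, because curves on it have zero intersection number with $F$. Thus $h(N')<h(N)$, and we reach a handlebody after finitely many steps.

\medskip
\emph{Step 2: the index.} Let $N$ be a handlebody of genus $g>0$. For a properly embedded disk $D$ in general position, put
\[
I(D)=\tfrac12|\partial D\cap\partial P|+|\partial D\cap\text{sutures}|-2.
\]
If $I(D)<0$, then $\partial D$ lies in $P$, lies in a face, or consists of one arc in $P$ and one arc in a face. In each case tautness shows that $\partial D$ is trivial in $\partial N$.

A \emph{disk system} is a family of $g$ disjoint disks which cut $N$ into a ball. Its disks have nonnegative index. Let $I(N)$ be the least total index of a disk system. We will lower the pair $(I(N),g)$ lexicographically.

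Suppose first that some system of total index $I(N)$ contains a disk $D$ of index zero. Slide all crossings with the sutures along the sutures into $P$, which does not change any index. Now $D$ is a bigon. Its sides are essential, since otherwise we could make $I(D)$ negative. Since $c(D)=0$, the triangle inequality shows that $D$ is tight. Cutting along $D$ lowers $g$ and does not raise $I(N)$.

We may therefore assume that all disks in all systems of total index $I(N)$ have positive index. Let $F$ be any connected tight surface. Among these systems, choose $\cD$ transverse to $F$ with least \emph{weight}. The weight is the number of points of $\partial\cD\cap\partial F$, where points in $R$ are counted twice. Since $F$ is incompressible, we may assume that $\cD\cap F$ contains no circles.

The surface $F$ cuts $\cD$ into \emph{fragments}, which are disks in $N'$. Each endpoint of an arc of $\cD\cap F$ adds $1$ to the total index: it creates either one suture crossing or two points on $\partial P'$. Each arc also creates one more disk, which subtracts $2$. So the indices of the fragments of a disk $D$ add up to $I(D)$.

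\medskip
\emph{Step 3: no fragment has negative index.} Suppose that $I(\Delta)<0$ for a fragment $\Delta$. It is not a whole disk of $\cD$, so $\partial\Delta$ runs over $F_+$ or $F_-$. Thus $\beta=\partial\Delta\cap R'$ is a circle or a single arc in one face of $N'$. By Lemma \ref{decomp}, $\beta$ cuts a disk $\Delta^*$ off that face, and the rest of $\partial\Delta^*$, if any, is an arc of $\partial P'$.

The seams meet $\Delta^*$ in arcs. None has both ends on $\partial P'$, because seams are essential. So some region $\delta$ of $\Delta^*$ cut along the seams is bounded by an arc of $\beta$ and an arc $\epsilon$ of one of three kinds. Either $\epsilon$ lies in a seam, or it consists of an arc in a seam and an arc in $\partial P'$, or it lies in $\partial P'$. The last case is needed only when $\Delta^*$ meets no seam, and then $\delta\subset F_\pm$.

Suppose that $\delta\subset R$. Then $\delta$ is a bigon between $\partial\cD$ and $\partial F$, or a triangle between $\partial\cD$, $\partial F$ and $\partial P$. No arc of $\partial\cD$ in $\delta$ has both ends on $\partial P$, since the total index is minimal. We may therefore pass to an innermost bigon or triangle and isotope $\partial\cD$ across it. This removes two points of $\partial\cD\cap\partial F$, or moves one from $R$ into $P$. It lowers the weight and preserves the index, a contradiction.

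Suppose that $\delta\subset F$. Passing to an outermost subdisk, we may assume that the interior of $\delta$ misses $\cD$. The arc $\epsilon\subset\partial F$ still crosses $\partial P$ at most once. Boundary-compress the adjacent disk $D\in\cD$ along $\delta$, obtaining $D_1$ and $D_2$. If $\epsilon$ does not cross $\partial P$, then $I(D_1)+I(D_2)=I(D)-2$, and each term is at least $-2$. If it does, then $I(D_1)+I(D_2)=I(D)-1$, and each term is at least $-1$. In both cases $I(D_j)\le I(D)$ for $j=1,2$. Since $[D]=[D_1]+[D_2]$ modulo $2$, one of the two can replace $D$ in the disk system. This lowers the weight without raising the index, again a contradiction.

\medskip
\emph{Step 4: the index drops.} The parts of $F$ cut along $\cD$ are $\pi_1$-injective in a ball, so they are disks. Hence the fragments cut $N'$ into balls, and $N'$ is a handlebody. Form the dual graph, with one vertex for each ball and one edge for each fragment.

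Each disk of $\cD$ has a fragment of positive index. Suppose that all fragments of positive index were loops in the graph. Then for each $D\in\cD$ there would be a closed curve in $N'$ meeting $D$ once and missing the other disks. These curves would form a basis of $H_1(N)$ disjoint from $F$, although $F$ is nonseparating.

So some fragment of positive index is not a loop, and it lies in a spanning tree. The fragments outside that tree form a disk system for $N'$. By Step 3, $I(N')<I(N)$.
\end{proof}

\section{Detecting boundary orders}\label{sec:detect}

We construct a cyclic order on the ball at the end of a hierarchy, carry it back through the hierarchy with Lemma \ref{glue}, and lift it to a linear order.

\subsection{Realizations}

Let $N$ be a piece with a taut pattern. Let $\cJ$ be a local system of linearly ordered sets on $P$ whose fibers have least elements.

For a connected ideal surface $\Phi$, the \emph{vertices} of its universal cover $\widetilde\Phi$ are the components of the preimage of $\Phi\cap P$. The orientation of $\Phi$ orders them cyclically. Each vertex $v$ carries a fiber $J_v$ of $\cJ$. The cyclic concatenation $\sum_vJ_v$ is a cyclically ordered $\pi_1(\Phi)$-set, and it defines a local system $\cC_\Phi$ on $\Phi$.

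Suppose that $\cX$ is a local system of cyclically ordered sets on $N$, with an embedding $\cJ\to\cX|_P$. Parallel transport in $\widetilde\Phi$ gives a map $\cC_\Phi\to\cX|_\Phi$. We call $\Phi$ \emph{positive} if this map is an embedding. A disconnected surface is positive if its components are. We call $\cX$ a \emph{realization} of $\cJ$ if every face is positive.

\begin{lemma}\label{local}
If $\Phi$ is cut along disjoint arcs which are essential in $\Phi$, then $\Phi$ is positive if and only if all the parts are.
\end{lemma}

\begin{proof}
The vertices of a part form a subset of those of $\widetilde\Phi$, which gives one direction. Conversely, the lifted parts are arranged in a tree, and two adjacent ones share exactly two vertices $v,w$. Positivity puts the remaining blocks of the first part in one of the two gaps between $J_v$ and $J_w$, and those of the second part in the other. So we may add the parts one at a time.
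\end{proof}

\begin{lemma}\label{ball}
If $N$ is a ball, then $\cJ$ has a realization.
\end{lemma}

\begin{proof}
The components of $P$ are disks. Cut the faces into triangles and bigons along essential arcs, and collapse each component of $P$ to a vertex. This gives a cell structure on $S^2$. It has no loop edges, because the arcs are essential. Put $\varepsilon(\sigma)=\pm1$ for a triangle $\sigma\subset R_\pm$ and $\varepsilon(\sigma)=0$ for a bigon. By tautness, the sum of $\varepsilon$ over all cells is zero.

Let $U$ be a nonempty proper set of 2-cells, and let $|\partial U|$ be the number of edges separating it from its complement. The oriented boundary of $U$ splits into simple cycles. A cycle of length $m\ge2$ bounds an ideal disk in $N$ with $c=m-2$. Hence $\|[U]\|\le|\partial U|-2$, where $U$ is oriented by the outward normal.

Let $U_\pm=U\cap R_\pm$, oriented as in $R_\pm$. Then $\rho=[R_+\setminus U_+]+[U_-]+[U]$, so
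\[
c(R_+)=\|\rho\|\le c(R_+)-c(U_+)+c(U_-)+|\partial U|-2.
\]
That is, $\varepsilon(U)\le|\partial U|-2$. Applying this also to the complement of $U$ gives $|\varepsilon(U)|<|\partial U|$.

By the max-flow min-cut theorem \cite{gale} on the dual graph, there is a real 1-cochain $u$ with $|u(e)|<1$ on every edge and with coboundary $\varepsilon$ on the outward-oriented cells. For each oriented edge put $w(e)=(1-u(e))/2\in(0,1)$. Then $w(e)+w(\bar e)=1$. Moreover, $w$ sums to $1$ around each cell, when the cell is oriented as in $R_\pm$.

Thus $w$ is a cocycle modulo $\Z$, and it is the coboundary of a map $\theta$ from the vertices to $\mathbb R/\Z$. The vertices of each cell have distinct images, and those of each triangle are in positive cyclic order. These are open conditions, so we may perturb $\theta$ to be injective. Concatenate the fibers $J_v$ in the cyclic order given by $\theta$. Every cell is positive, so every face is positive by Lemma \ref{local}.
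\end{proof}

\begin{theorem}\label{realize}
For every taut pattern on a piece, every $\cJ$ has a realization. Given a tight surface $F$, the realization can be chosen so that $F$ is positive.
\end{theorem}

\begin{proof}
Let $F$ be tight, and suppose that $\cJ|_{P'}$ has a realization $\cX$ on each component of $N'$. We show that $\cJ$ has a realization on $N$ in which $F$ is positive. The first claim then follows from Proposition \ref{hierarchy} and Lemma \ref{ball} by induction. The second follows from the first and Lemma \ref{decomp}.

Cut the faces of $N'$ along the seams. By Lemma \ref{local}, the surfaces $F_+$ and $F_-$ are positive, and so are the parts into which $\partial F$ cuts the old faces. Both $F_+\subset R'_+$ and $F_-\subset R'_-$ carry the orientation of $F$. So we have embeddings $\cC_F\to\cX|_{F_\pm}$.

We check the stabilizer hypothesis of Lemma \ref{glue} on a component $F_0$ of $F$. If $c(F_0)=0$, then $\pi_1(F_0)$ is cyclic. Otherwise, glue hyperbolic ideal triangles without shearing. This makes $\pi_1(F_0)$ a torsion-free Fuchsian group and embeds the vertices of $\widetilde F_0$ in $\partial\mathbb H^2$ in their cyclic order. A cut of $\cC_{F_0}$ restricts to a cut of the set of least elements of the blocks, and hence to a cut of the vertex set. The stabilizer of the cut fixes its initial point in $\partial\mathbb H^2$, so it is cyclic.

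Lemma \ref{glue} now gives a local system on $N$ in which the two embeddings of $\cC_F$ agree. In particular, the embeddings of $\cJ$ agree along $F\cap P$, and $F$ is positive. The faces of $N$ are positive by Lemma \ref{local}.
\end{proof}

\subsection{Lifting to a linear order}\label{lift}

Suppose that $P$ is connected. Let $X$ be the fiber of a realization and $J\subset X$ the fiber of $\cJ$, with least element $*$. Cut $X$ at $*$, order $\widetilde X=\Z\times X$ lexicographically, and let $z$ be the shift in the first coordinate.

Every automorphism of $X$ lifts to an automorphism of $\widetilde X$ which commutes with $z$, uniquely up to powers of $z$. Since $H^2(N;\Z)=0$, the action of $\pi_1(N)$ lifts. The lift can be changed by any class $\psi\in H^1(N;\Z)$.

The group $\pi_1(P)$ fixes $*$. So there is a homomorphism $\tau:\pi_1(P)\to\Z$ such that
\begin{equation}\label{eq:lift}
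\gamma\cdot(k,y)=(k+\tau(\gamma),\gamma y)\qquad(\gamma\in\pi_1(P)).
\end{equation}
The number $\tau(\gamma)$ is the translation number of $\gamma$ relative to $z$. It therefore depends only on the conjugacy class of $\gamma$ in $\pi_1(N)$. Changing the lift by $\psi$ replaces $\tau$ by $\tau+\psi|_P$.

\subsection{Proof of Theorem \ref{thmA}}

Take $P=S$ and $R=\emptyset$. This pattern is taut. Let $F$ be a tight surface representing $\alpha$. It has no sides, and $-\chi(F)=x(\alpha)$ by Lemma \ref{half}. Put $\Sigma=\pi_1(S)$ and
\[
J=\{*\}+\sum_o(\Sigma,o),
\]
where the sum runs over all left orders $o$ on $\Sigma$, arranged in any way. By Theorem \ref{realize}, $J$ has a realization in which $F$ is positive. Choose any lift, and let $\tau$ be as in \eqref{eq:lift}.

If $\tau(\gamma)>0$, then $\gamma$ moves every point of $\widetilde X$ up, and so does every conjugate of $\gamma$. Hence the order at any point of $\widetilde X$ satisfies \eqref{eq:detect}. Let $o$ be $\tau$-positive, and let $1_o\in J$ be the identity element of the summand $(\Sigma,o)$. By \eqref{eq:lift}, the order at $(0,1_o)$ compares elements of $\Sigma$ first by $\tau$ and then by $o$. So it extends $o$. Thus $\tau$ is detected. The lift was arbitrary, which proves (2).

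The two boundary curves of an annulus, with the boundary orientation, are conjugate to each other's inverses. So $\tau$ vanishes on the boundary of any annulus in $N$. A class $\beta$ with $x(\beta)=0$ is represented by annuli, and hence $\tau(\partial\beta)=0$.

Now let $F_0$ be a component of $F$ with $\chi(F_0)<0$. Since $F_0$ is positive, $X$ contains an invariant copy of the set of cusps of a finite-area Fuchsian group $\pi_1(F_0)$, in its cyclic order. The preimage of this set in $\widetilde X$ carries the action of a lift of the Fuchsian group to $\widetilde{PSL}_2(\mathbb R)$. For any such lift, the translation numbers of the boundary curves add up to the relative Euler number $\pm\chi(F_0)$; see \cite{goldman}. The sign depends only on orientation conventions, so it is the same for all components. Therefore $\tau(\partial\alpha)=\pm x(\alpha)$. Replacing $\tau$ by $-\tau$ if necessary proves (1). \qed

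\medskip
We also need a statement for tangles whose full boundary may be compressible. The boundary of a tangle exterior is the union of $C'$ and $n$ annuli, which we call \emph{tubes}.

\begin{prop}\label{tubes}
Let $T$ be an $n$-string tangle exterior with $n\ge2$, in which $C'$ is incompressible. Then every ordered $\pi_1(C')$-set $J$ embeds in an ordered $\pi_1(T)$-set with the following property. For each tube, if we transport $J$ from the two ends of the tube to its middle, then one copy lies entirely below the other.
\end{prop}

\begin{proof}
Take $P=C'$, let $R_+$ be the union of the tubes, and let $R_-=\emptyset$. The double is irreducible and has $n\ge2$ torus boundary components, so these are incompressible. Since $c(R_\pm)=0$, the pattern is taut.

Realize $\{*\}+J$ and lift as in Section \ref{lift}. The meridians of the $n$ strings form a basis of $H_1(T)$, so we can choose the lift to give them translation number zero. Conjugates of these meridians generate $\pi_1(C')$, so $\tau=0$, and $\{0\}\times J$ is an invariant copy of $J$. Each tube is positive, so the two copies of $\{*\}+J$ over it are blocks of the cyclic order which do not interleave. Their lifts do not interleave either.
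\end{proof}

\section{Orders on Dehn fillings}\label{sec:fill}

\subsection{The middle piece}

Fix $r\in\Q$, let $V$ be the filling solid torus, and put $S_i=\partial T_i$. The curves of $\partial C'$ cut $\partial V$ into tubes $A_1,\dots,A_{2n}$, numbered in order along $K$ with indices modulo $2n$. The odd tubes lie in $S_1$ and the even tubes in $S_2$. Since $r\ne\infty$, every tube is $\pi_1$-injective in $V$.

Let $W$ be a regular neighborhood of $C'\cup V$, so that
\[
M(r)\cong T_1\cup_{S_1}W\cup_{S_2}T_2.
\]
For either value of $i$, the manifold $W$ is obtained by gluing $S_i\times I$ to $V$ along $n$ tubes. It is therefore irreducible, and $\pi_1(W)$ is left-orderable by Theorem \ref{brw}. The same argument applies to $T_2\cup V$.

\begin{lemma}\label{extendW}
The group $\pi_1(S_i)$ injects into $\pi_1(W)$, and every left order on it extends to $\pi_1(W)$.
\end{lemma}

\begin{proof}
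Let $o$ be a left order on $\pi_1(S_i)$. Put the local system with fiber $(\pi_1(S_i),o)$ on $S_i\times I$ and the empty local system on $V$. By Remark \ref{linear}, $(\pi_1(S_i),o)$ embeds in an ordered $\pi_1(W)$-set. Take the order at the image of $1$.
\end{proof}

Let $\ell_k$ be a loop which crosses $A_k$ once in the direction of $K$ and returns through $C'$. The group $H_1(S_i)$ is generated by $H_1(C')$ and the loops $\ell_k\subset S_i$. For a class $\tau_i\in H^1(S_i;\Z)$ which vanishes on $C'$, put
\[
s(\tau_i)=\sum_{\ell_k\subset S_i}\tau_i(\ell_k).
\]
Let $\alpha_i\in H_2(T_i,S_i)$ be dual to linking number with $K$. Then $\partial\alpha_i$ meets each meridian algebraically once, and so $s(\tau_i)=\pm\tau_i(\partial\alpha_i)$.

\begin{lemma}\label{total}
Suppose that $\tau_1$ and $\tau_2$ vanish on $C'$ and that $s(\tau_1)+s(\tau_2)=0$. Then they extend to a class $\tau\in H^1(W;\Z)$.
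\end{lemma}

\begin{proof}
The space $W$ is homotopy equivalent to a graph of spaces with two vertex spaces, $C'$ and $V$, and one edge for each curve of $\partial C'$. The images of the loops $\ell_k$ generate the first homology of the underlying graph, with the single relation $\sum_k\ell_k=0$. So the prescribed values define a class on the graph, and we pull it back.
\end{proof}

We will use two further observations. First, the meridians form a basis of $H_1(T_i)$. So by Theorem \ref{thmA}(2), \emph{the class in Theorem \ref{thmA} can be chosen to vanish on $C'$}. This does not affect (1), since $\psi|_{S_i}$ vanishes on boundaries.

Second, let $\tau:G\to\Z$ be a homomorphism. The $\tau$-positive orders on $G$ form a conjugation-invariant set. If a $\tau$-positive order on a subgroup extends to $G$, then it has a $\tau$-positive extension: compare elements by $\tau$ first, and by the given extension second.

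\subsection{Proof of Theorem \ref{thmB}}

Put $x_i=x(\alpha_i)$. There are two cases.

\medskip
\emph{Case 1: $x_1>0$ and $x_2>0$.} By Theorem \ref{thmA}, and since detection is preserved by a change of sign, there are detected classes $\tau_i$ which vanish on $C'$ and satisfy
\[
s(\tau_1)=x_1,\qquad s(\tau_2)=-x_2.
\]
By Lemma \ref{total}, the classes $x_2\tau_1$ and $x_1\tau_2$ extend to a class $\tau\in H^1(W;\Z)$. An order on $\pi_1(S_i)$ is $\tau$-positive if and only if it is $\tau_i$-positive.

Give $\pi_1(T_i)$ the set of all left orders which satisfy \eqref{eq:detect} for $\tau_i$. This set is conjugation-invariant. Since $\tau_i$ is detected, it restricts to exactly the set of $\tau_i$-positive orders on $\pi_1(S_i)$, which is nonempty. Give $\pi_1(W)$ the set of all $\tau$-positive orders. By Lemma \ref{extendW}, this restricts to the same set of orders on each $\pi_1(S_i)$. Theorem \ref{bgc} shows that
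\[
\pi_1(M(r))=\pi_1(T_1)*_{\pi_1(S_1)}\pi_1(W)*_{\pi_1(S_2)}\pi_1(T_2)
\]
is left-orderable.

\medskip
\emph{Case 2: one of the norms vanishes, say $x_1=0$.} Apply Theorem \ref{thmA} to a class of positive norm in $T_1$. This gives a detected class $\tau_1\ne0$ which vanishes on $C'$ and has $s(\tau_1)=0$. In particular $n\ge2$. By Lemma \ref{total} with $\tau_2=0$, the class $\tau_1$ extends to a class $\tau$ on $T_2\cup V$.

We claim that every $\tau_1$-positive order $o$ on $\pi_1(S_1)$ extends to $\pi_1(T_2\cup V)$. Granting this, the argument of Case 1 applies to the splitting $M(r)=T_1\cup_{S_1}(T_2\cup V)$ and completes the proof.

Let $L=(\pi_1(S_1),o)$, and let $\cL$ be the corresponding local system on $S_1$. Since $o$ is $\tau_1$-positive, $L$ is the concatenation of its \emph{levels} $L_j=\tau_1^{-1}(j)$. Each level is invariant under $\pi_1(C')$. We extend $\cL$ over $T_2$, then over $V$, and then glue.

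\smallskip
\emph{The extension over $T_2$.} Apply Proposition \ref{tubes} to the concatenation of $L$ and its reverse. We obtain an ordered $\pi_1(T_2)$-set $X^+$ which contains $L$, and whose reverse $X^-$ also contains $L$. For each even $k$, let $\epsilon_k=\pm1$ record which of the two copies of $L$ over $A_k$ is lower in $X^+$. In $X^-$ the corresponding sign is $-\epsilon_k$.

Given a function $\sigma:\Z\to\{\pm1\}$, to be chosen below, put
\[
X=\sum_{j\in\Z}X^{\sigma(j)}.
\]
Embed $L$ in $X$ by sending $L_j$ into the $j$th summand.

\smallskip
\emph{The extension over $V$.} For odd $k$, let $L^k$ be the fiber of $\cL$ over $A_k$. It is an ordered set on which the meridian acts, preserving each level. Crossing $A_k$ shifts the numbering of the levels by $\pm\tau_1(\ell_k)$, with a sign independent of $k$. These shifts add up to zero. So we can number the levels $L^k_m$ and choose integers $h_k$, for even $k$, with the following property. Over $A_k$, both $L^{k-1}_m$ and $L^{k+1}_m$ lie in the summand of $X$ numbered $m+h_k$. The integers $h_k$ are not all equal, because $\tau_1\ne0$.

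Over an even tube $A_k$, one of the blocks $L^{k-1}_m$ and $L^{k+1}_m$ lies entirely below the other, according to the sign $\epsilon_k\sigma(m+h_k)$. Choose even $k,k'$ with $d=h_{k'}-h_k\ne0$. Choose $\sigma$ so that $\sigma(j+d)=-\epsilon_k\epsilon_{k'}\sigma(j)$ for all $j$. Then, for every $m$, the $n$ signs are not all equal.

Consequently, the $n$ inequalities among the cyclically arranged blocks $L^1_m,L^3_m,\dots,L^{2n-1}_m$ do not form a directed cycle. Concatenate these blocks in an order which satisfies all of them, and then concatenate over $m\in\Z$. This orders $\bigsqcup_{k\text{ odd}}L^k$ invariantly under the meridian. By Lemma \ref{cyclic}, the result embeds in an ordered $\pi_1(V)$-set $Y$.

\smallskip
\emph{The gluing.} For each even $k$, the sets $X$ and $Y$ induce the same order on $L^{k-1}\sqcup L^{k+1}$. Apply Remark \ref{linear} to $T_2\sqcup V$, glued along the even tubes, with this set as the fiber of $\cC$ over $A_k$. In the resulting local system on $T_2\cup V$, the embeddings of $\cL$ over $C'$ and over the odd tubes agree along $\partial C'$. So $L$ embeds in an ordered $\pi_1(T_2\cup V)$-set. This proves the claim, and also shows that $\pi_1(S_1)$ injects into $\pi_1(T_2\cup V)$. \qed

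\begin{remark}\label{onesided}
In Case 2, the only property of $T_2$ that we used is that $C'$ is incompressible in it.
\end{remark}

\section{Knots with all slopes orderable}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thmC}]
A compact hyperbolic manifold with totally geodesic boundary has incompressible boundary and contains no essential annulus. A nonzero class of norm zero in a tangle exterior would give a nonseparating annulus, which is essential. So Theorem \ref{thmB} applies.

The manifold $M(r)$ is irreducible, because it is the union of the irreducible manifolds $T_1$, $W$ and $T_2$ along incompressible surfaces. If $n=2$, then $C$ is an essential Conway sphere, and $M(r)$ is not an $L$-space by \cite{lmz}.
\end{proof}

Hyperbolic tangles are plentiful. By Myers \cite{myers}, every tangle with $n\ge2$ strings is homotopic rel endpoints to a hyperbolic one. Thus, given any knot and any sphere which meets it transversely in at least four points, crossing changes away from the sphere produce a knot to which Theorem \ref{thmC} applies. Wu \cite{wu2} determined which algebraic tangles are hyperbolic, and these give arborescent examples.

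For a concrete example, take Thurston's knotted Y \cite[Section 3.3]{thbook}. Its exterior is that of a $\theta$-curve, and it is hyperbolic with totally geodesic boundary. Removing a neighborhood of one edge of the $\theta$-curve from $S^3$ leaves a hyperbolic 2-string tangle. Theorem \ref{thmC} applies to every knot formed from two copies of this tangle, for any gluing map.

\section{Future directions}\label{sec:future}

\subsection{The remaining tangles}

Two kinds of tangle exterior are excluded from Theorem \ref{thmB}: those with compressible boundary, and those whose Thurston norm vanishes identically. Remark \ref{onesided} allows such a tangle on one side, provided the other side is as in Case 2. In general they remain open.

For compressible boundary, Proposition \ref{tubes} still extends every order from the punctured sphere to the tangle. What is missing is an action in which the tubes shift the levels by integers, and our rescaling depends on that.

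\subsection{Foliations and Floer homology}

For $n\ge3$, Theorem \ref{thmC} and the $L$-space conjecture predict that a union of two hyperbolic tangles is never an $L$-space knot. This would be a large case of the Baker-Moore conjecture. It would follow if the detected classes of Theorem \ref{thmA} could be realized by taut foliations which glue across $W$. For torus boundary, the corresponding foliation statement is Conjecture 1.6 of \cite{bgh1}.

\end{document}
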